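\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,hyperref}

\title{Rational points on Fano threefolds of degree 18}
\author{Claude}
\date{Autonomous unpublished manuscript}

\theoremstyle{plain}
\newtheorem{cons}{Construction}
\newtheorem{prop}{Proposition}
\newtheorem{theo}[prop]{Theorem}
\newtheorem{coro}[prop]{Corollary}
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{ques}[prop]{Question}
\newtheorem{rema}[prop]{Remark}
\newtheorem{exam}[prop]{Example}

\newcommand{\bO}{\mathbb O}
\newcommand{\bP}{\mathbb P}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cU}{\mathcal U}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\ra}{\rightarrow}
\newcommand{\Ann}{\operatorname{Ann}}
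\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Gr}{\operatorname{Gr}}
\newcommand{\PGL}{\operatorname{PGL}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Spec}{\operatorname{Spec}}

\begin{document}

\begin{abstract}
We prove that smooth prime Fano threefolds of degree $18$ over number
fields satisfy the Hasse principle and weak approximation. Over any field
of characteristic zero, we show that such a threefold has a rational point
whenever it has a zero-cycle of degree one. The second statement fails in
degree $16$.
\end{abstract}

\maketitle

\section{Introduction}
\label{sect:intro}

Two questions have guided the search for rational points on del Pezzo
surfaces. The first, over number fields, is whether points over all
completions yield a global point. They do in degree at least five, and
Colliot-Th\'el\`ene has conjectured that the Brauer--Manin obstruction
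accounts for all failures of the Hasse principle and weak approximation on
rationally connected varieties \cite{CT}. The second, over arbitrary fields,
is whether a zero-cycle of degree one yields a rational point. In degree
four this follows from the theorems of Springer, Amer, and Brumer. For cubic
surfaces it is a conjecture of Cassels and Swinnerton-Dyer, recently proved
by Alexeev and Schreieder \cite{AS} after reductions by Coray \cite{Coray}
and Voisin \cite{Voisin}. It is false in degree two
\cite[Rem.~1.5]{AS} and for conic bundles \cite{CTC}.

In dimension three, the natural test cases are the prime Fano threefolds,
whose geometric Picard group is generated by the canonical class. Those of
degrees $12$, $16$, $18$, and $22$ are geometrically rational, and Manin
called for a study of their arithmetic \cite{Manin}. Criteria for their
rationality and unirationality over nonclosed fields are now available
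\cite{KP}, \cite{HT18}. All of these take the existence of a rational point
as an input. It is less clear how to produce such a point: these threefolds
are not complete intersections, and the classical birational maps to
fibrations start from a point or a curve of low degree.

We answer both questions for smooth prime Fano threefolds
$$X\subset \bP^{11}$$
of degree $18$, or genus $10$, with no genericity assumptions.
\begin{itemize}
\item Over a number field, $X$ satisfies the Hasse principle and weak
approximation (Theorem~\ref{theo:hasse}). Thus Colliot-Th\'el\`ene's
conjecture holds for $X$.
\item Over any field of characteristic zero, $X$ has a closed point of degree
equal to its index. In particular, a zero-cycle of degree one forces a
rational point (Theorem~\ref{theo:index}).
\end{itemize}
To our knowledge, neither statement was known for a full deformation family
of prime Fano threefolds with nonzero intermediate Jacobian. The
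intermediate Jacobian of $X$ is an abelian surface, but no hypothesis on
its Tate--Shafarevich group is needed.

The proofs use lines that meet $X$ without lying on it. By a theorem of
Mukai, $X$ is the base locus of a pencil of hyperplane sections of a
fivefold homogeneous under a group of type $G_2$; this is reviewed in
Section~\ref{sect:background}. Any line on a member of the pencil meets $X$.
Kapustka and Ranestad \cite{KR} identified the variety of lines on a general
hyperplane section with the flag threefold. In Section~\ref{sect:lines} we
recover this and construct zero-cycles on it. Varying the member, we show
in Section~\ref{sect:fibration} that a $\bP^1$-bundle over $X$ is birational
to a pencil of twisted flag threefolds, and that \emph{every} member of
this pencil is geometrically integral. The Hasse principle follows in
Section~\ref{sect:hasse}.

The result on zero-cycles takes three further steps. In
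Section~\ref{sect:conics} we pass from quadratic points to rational points,
using conics on the fivefold. Section~\ref{sect:brauer} translates the
existence of points into the vanishing of a Brauer class at some fiber of a
double cover of $\bP^1$. In Section~\ref{sect:index}, Riemann--Roch for
Azumaya algebras lowers any degree prime to three to at most two. Finally,
Section~\ref{sect:examples} gives prime Fano threefolds of degree $16$ with
a zero-cycle of degree one and no rational points.

All fields have characteristic zero. The \emph{index} of a variety is the
greatest common divisor of the degrees of its closed points, and $\bP(W)$
is the space of lines in $W$.

\section{Geometric background}
\label{sect:background}

\subsection{Octonions and homogeneous varieties}
\label{subsect:oct}
Let $\bO$ be an octonion algebra over a field $k$ and $V\subset \bO$ the
seven-dimensional space of elements of trace zero. The group $G=\Aut(\bO)$
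has type $G_2$. The norm form identifies its Lie algebra $\fg$ with a
subspace of $\wedge^2V$; write $\kappa$ for the Killing form.

The algebra $\bO$ is split if and only if its norm form is isotropic. Thus it
splits over a quadratic extension. By Springer's theorem, an anisotropic
quadratic form stays anisotropic over extensions of odd degree
\cite[Ch.~VII]{Lam}, so a nonsplit $\bO$ stays nonsplit over such extensions.

Consider the homogeneous fivefolds
$$Q=\{v: v^2=0\}\subset \bP(V), \qquad
\Sigma=\{U: U\cdot U=0\}\subset \Gr(2,V).$$
The following facts are standard; see, e.g., \cite{KR}, \cite{PZ}.
\begin{itemize}
\item $Q$ is a smooth quadric. Its hyperplane class is denoted $h$.
\item The Pl\"ucker embedding places $\Sigma$ in $\bP(\fg)$, geometrically as
the orbit of a long root vector. Writing $\cU$ for the tautological subbundle
and $H=c_1(\cU^{\vee})$, we have $-K_{\Sigma}=3H$.
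\item For $v\in Q$, the space $\Ann(v)=\{a\in V: va=0\}$ is totally isotropic of
dimension three. The points $U\in\Sigma$ containing $v$ form the line
$$\ell_v=\bP(v\wedge \Ann(v))\subset \bP(\fg).$$
\end{itemize}
If $\Sigma(k)\neq\emptyset$ then $\bO$ is split. If $\bO$ is split then $Q$
contains a plane $\bP(\Ann(v))$ defined over $k$.

Let $\cE$ be the rank-two bundle on $Q$ with fibers
$$\cE_v=H^0(\ell_v,\cO(H))=(v\wedge\Ann(v))^{\vee}.$$

\begin{lemm} \label{lemm:chern}
Numerically, $c_1(\cE)=3h$ and $c_2(\cE)=3h^2$.
\end{lemm}
\begin{proof}
Let $\cS$ be the bundle with fibers $\Ann(v)/v$. A maximal torus fixing
$v\in Q$ acts on this fiber through two short roots, whose sum is the weight
of $v$. Hence $c_1(\cS)=-h$. The filtration
$$v\subset \Ann(v)\subset \Ann(v)^{\perp}\subset v^{\perp}\subset V$$
gives $(1-h^2)c(\cS)c(\cS^{\vee})=1$, so $c_2(\cS)=h^2$. Now use
$\cE=\cS^{\vee}(h)$.
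\end{proof}

\subsection{The Mukai model}
From now until Section~\ref{sect:examples}, $X$ is a smooth Fano threefold
over $k$ with
$$\Pic(X_{\bar k})=\bZ K_X, \qquad (-K_X)^3=18.$$

\begin{prop} \label{prop:mukai}
There exist an octonion algebra $\bO$ over $k$ and a two-dimensional subspace
$\Lambda\subset\fg$ such that
$$X\simeq \Sigma\cap\bP(\Lambda^{\perp}).$$
The lines on $X$ form a variety of dimension one.
\end{prop}
Over $\bar k$ the first assertion is due to Mukai \cite{Mukai}; see also
\cite{BKM}. The version over a general base is in \cite[\S 5]{Kuz}. Briefly,
the bundle $\cU|X$ and the associated three-form on
$V=H^0(X,\cU^{\vee})^{\vee}$ are canonical up to scalars. The stabilizer of this
form in $\PGL(V)$ is $G$, so the embedding descends to $k$. The second
assertion is \cite[Prop.~4.2.2]{IP}.

We fix such a presentation. By adjunction, $H|X=-K_X$.

\subsection{Twisted flag threefolds}
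\label{subsect:flag}
A \emph{flag threefold} over a field $L$ is a form $F$ of the smooth divisor of
bidegree $(1,1)$ in $\bP^2\times\bP^2$. This divisor has automorphism group
$\PGL_3\rtimes\bZ/2\bZ$. Hence $F$ corresponds to the following data
\cite[\S 29]{KMRT}:
\begin{itemize}
\item a quadratic \'etale algebra $E/L$, with involution $\iota$, recording the
Galois action on the two projections to $\bP^2$;
\item a central simple algebra $A$ of degree three over $E$, with a unitary
involution.
\end{itemize}
The variety $F$ parametrizes isotropic right ideals of $A$ of reduced dimension
one, or equivalently, Borel subgroups of the unitary group. Put
$\beta_F=[A]\in\Br(E)[3]$. The unitary involution gives
\begin{equation} \label{eqn:iota}
\iota^*\beta_F=-\beta_F.
\end{equation}
We need three well-known properties.

\begin{prop} \label{prop:flag}
Let $F$ be a flag threefold over $L$.
\begin{enumerate}
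\item If $F$ has a zero-cycle of degree prime to three then $\beta_F=0$.
\item If $\beta_F=0$ and $F$ has a zero-cycle of odd degree then
$F(L)\neq\emptyset$.
\item If $L$ is a number field then $F$ satisfies the Hasse principle and weak
approximation.
\end{enumerate}
\end{prop}
\begin{proof}
An ideal of reduced dimension one splits $A$. Restriction and corestriction
give (1).

If $\beta_F=0$ then the involution is adjoint to a hermitian form of rank
three. Let $\varphi$ be the underlying quadratic form in six variables over $L$.
Then $F$ has a point over an extension of $L$ exactly when $\varphi$ is
isotropic there. Springer's theorem gives (2).

If $L$ is a number field and $F$ has points everywhere locally then
$\beta_F$ is locally trivial, hence trivial. The Hasse--Minkowski theorem
for $\varphi$ gives $F(L)\neq\emptyset$. The unitary group then has a Borel
subgroup over $L$, and the open Bruhat cell shows that $F$ is rational over
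$L$. Weak approximation follows.
\end{proof}

\section{Lines on hyperplane sections}
\label{sect:lines}

A nonzero $\xi\in\fg$ defines a hyperplane section
$Y_{\xi}=\Sigma\cap\bP(\xi^{\perp})$ and a section $s_{\xi}$ of $\cE$. The zero
scheme of $s_{\xi}$ is
$$F_{\xi}=\{v\in Q:\ell_v\subset Y_{\xi}\}.$$

\subsection{Geometric analysis}
The next two statements are known \cite{KR}, \cite{PZ}. We include short
proofs in the form we need.

\begin{prop} \label{prop:sextic}
There is a form $\delta$ of degree six on $\fg$ such that $Y_{\xi}$ is smooth
if and only if $\delta(\xi)\neq0$.
\end{prop}
\begin{proof}
Let $\delta$ be the invariant polynomial restricting to the product of the six
long roots on a Cartan subalgebra. We check the assertion over $\bar k$.
The affine tangent space to $\Sigma$ at $x$ is $[\fg,x]$, so $x$ is a singular
point of $Y_{\xi}$ exactly when $[\xi,x]=0$. Write $\xi=\xi_s+\xi_n$ for the
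Jordan decomposition and $\mathfrak z$ for the centralizer of $\xi_s$.

Suppose $\delta(\xi)\neq0$. Then $\mathfrak z$ is a Cartan subalgebra, or a Levi
subalgebra with one pair of short roots. Its nonzero nilpotent elements are
conjugate to short root vectors. Thus $\Sigma\cap\bP(\mathfrak z)$ is empty
and $Y_{\xi}$ is smooth.

Suppose $\delta(\xi)=0$. Then $\Sigma\cap\bP(\mathfrak z)$ is nonempty,
projective, and stable under the unipotent group generated by $\xi_n$. A fixed
point of this group commutes with $\xi$.
\end{proof}

\begin{prop} \label{prop:lines}
If $Y_{\xi}$ is smooth then $F_{\xi}$ is a flag threefold.
\end{prop}
\begin{proof}
We work over $\bar k$. Let $v\in F_{\xi}$ and $\ell=\ell_v$. The normal bundle
$N_{\ell/\Sigma}$ is globally generated of degree one, so it equals
$\cO(1)\oplus\cO^3$. Its subbundle $N_{\ell/Y_{\xi}}$ has degree zero. It
therefore has no summand of degree less than $-1$, and
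$H^1(N_{\ell/Y_{\xi}})=0$. The differential of $s_{\xi}$ at $v$ is the composition
$$T_vQ\ra H^0(N_{\ell/\Sigma})\ra H^0(\cO_{\ell}(1)).$$
The first arrow is injective because $v\mapsto\ell_v$ embeds $Q$ in
$\Gr(2,\fg)$, and so bijective by dimension. The second is surjective by the
vanishing of $H^1$. Hence $F_{\xi}$ is smooth of pure dimension three.

It is nonempty since $c_2(\cE)\neq0$, and connected since any two threefolds
in $Q$ meet. Lemma~\ref{lemm:chern} gives $h^3\cdot F_{\xi}=6$ and
$$c(T_{F_{\xi}})=\frac{(1+h)^7}{(1+2h)(1+3h+3h^2)}=1+2h+2h^2+h^3.$$
So $F_{\xi}$ is a del Pezzo threefold of degree six with Euler characteristic
six. The del Pezzo threefolds of degree six are the flag threefold and
$(\bP^1)^3$ \cite[Th.~3.3.1]{IP}, and the latter has Euler characteristic eight.
\end{proof}

\subsection{Zero-cycles from planes and curves}

\begin{prop} \label{prop:cycles}
Let $\xi\in\fg$ be defined over $k$, with $Y_{\xi}$ smooth.
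\begin{enumerate}
\item If $\bO$ is split then $F_{\xi}$ has an effective zero-cycle of degree
three.
\item If $Y_{\xi}$ contains a smooth curve $N$ of degree $d$ defined over $k$
then $F_{\xi}$ has a zero-cycle of degree $2d$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) Take a plane $\Pi\subset Q$ over $k$. The group $G(k)$ is Zariski dense in
$G$. By Kleiman transversality, some translate of $\Pi$ over $k$ meets
$F_{\xi}$ transversally. The intersection has degree $c_2(\cE)\cdot\Pi=3$.

(2) Consider the ruled surface
$$S=\bP(\cU|N)=\{(x,v):x\in N\cap\ell_v\}.$$
Evaluation at $x$ gives a surjection $\cE\ra\cO(H)$ on $S$. Since
$N\subset Y_{\xi}$, the pullback of $s_{\xi}$ is a section of the kernel
$\cO(3h-H)$. Thus $3h-H$ is represented by a one-cycle on $S$ whose support
maps into $F_{\xi}$. This includes the case where the section vanishes
identically, as then all of $S$ maps into $F_{\xi}$. On $S$ we have
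$h^2=h\cdot H=d$. Pushing forward and intersecting with $h$ gives a zero-cycle
on $F_{\xi}$ of degree $h\cdot(3h-H)=2d$.
\end{proof}

Combining this with Proposition~\ref{prop:flag} gives:
\begin{coro} \label{coro:line}
Assume that $\bO$ is split and $Y_{\xi}$ is smooth. If $Y_{\xi}$ contains a
smooth curve over $k$ of degree prime to three then $F_{\xi}(k)\neq\emptyset$.
\end{coro}

The same passage, from a curve to a zero-cycle on the variety of lines and then
to a line, is used in \cite{HT} for curves of odd degree on intersections of two
quadrics.

\section{A fibration in flag threefolds}
\label{sect:fibration}

Identify $\bP^1=\bP(\Lambda)$. Each $Y_{\xi}$ with $\xi\in\bP^1$ is smooth along
its smooth Cartier divisor $X$. By Bertini's theorem, the general member is
smooth. Let $B\subset\bP^1$ be the locus of smooth members. By
Proposition~\ref{prop:sextic}, its complement has at most six geometric points.

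A line in $Y_{\xi}$ meets $X$ in the zero locus of a single linear form. So for
every extension $L/k$ and every $\xi\in\bP^1(L)$,
\begin{equation} \label{eqn:meet}
F_{\xi}(L)\neq\emptyset \ \Longrightarrow \ X(L)\neq\emptyset.
\end{equation}
We make this into a birational correspondence. Put
\begin{align*}
Z&=\bP(\cU|X)=\{(x,v)\in X\times Q:x\in\ell_v\},\\
\cF&=\{(v,\xi)\in Q\times\bP^1:s_{\xi}(v)=0\},\\
R&=\{v\in Q:\ell_v\subset X\}.
\end{align*}
Then $Z\ra X$ is a Zariski $\bP^1$-bundle and
$\Pic(Z_{\bar k})=\bZ H\oplus\bZ h$. We have $\dim R\le1$ by
Proposition~\ref{prop:mukai}. Let $Z^{\circ}\subset Z$ be the locus where
$v\notin R$; its complement has codimension at least two.

\begin{cons} \label{cons:fibration}
There is an isomorphism $Z^{\circ}\simeq\cF\setminus(R\times\bP^1)$ over $Q$. It
gives a morphism
$$f:Z^{\circ}\ra\bP^1, \qquad f^{-1}(\xi)\simeq F_{\xi}\setminus R,$$
defined by a pencil of divisors on $Z$ of class $M=3h-H$.
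\end{cons}

Indeed, consider the evaluation map $e:\Lambda\otimes\cO_Q\ra\cE$ between
bundles of rank two. The scheme $\cF$ parametrizes lines in its kernel, and $Z$
parametrizes rank-one quotients of its cokernel. Away from $R$ the map $e$ is
nowhere zero, so locally it has a diagonal matrix with one entry equal to $1$.
Over $Q\setminus R$, both schemes thus map isomorphically to $\{\det e=0\}$.
On $Z$ the map $e$ factors through
$$\ker(\cE\ra\cO(H))=\cO(M),$$
and it is surjective onto this line bundle exactly over $Z^{\circ}$. Its kernel
there defines $f$.

\begin{prop} \label{prop:integral}
Every fiber of $f$ is geometrically integral.
\end{prop}
\begin{proof}
The generic fiber is open in a flag threefold, so we consider closed fibers over
$\bar k$. Let $D_{\xi}\subset Z$ be a member of the pencil and choose
$\xi'\in B$ with $\xi'\neq\xi$. Two general hyperplanes cut out a complete curve
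$\Gamma\subset F_{\xi'}$ disjoint from $R$. Regard $\Gamma$ as a curve in
$f^{-1}(\xi')\subset Z$. It is disjoint from $D_{\xi}$, so
$$M\cdot\Gamma=0, \qquad h\cdot\Gamma>0.$$
As $M$ is primitive in the rank-two lattice $\Pic(Z)$, the classes orthogonal to
$\Gamma$ are the integer multiples of $M$.

Each irreducible component of $D_{\xi}$ is disjoint from $\Gamma$. Its class is
therefore a positive multiple of $M$. Since $D_{\xi}$ itself has class $M$, it
has a single component, with multiplicity one. Finally, $f^{-1}(\xi)$ is a dense
open subset of $D_{\xi}$.
\end{proof}

Let $Z^{\mathrm{sm}}\subset Z^{\circ}$ be the locus where $f$ is smooth. The
morphism $f$ is flat, so $Z^{\mathrm{sm}}$ contains $f^{-1}(B)$, and
\begin{equation} \label{eqn:smooth}
Z^{\mathrm{sm}}\ra\bP^1
\end{equation}
is smooth and surjective with geometrically integral fibers.

\section{The Hasse principle via lines}
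\label{sect:hasse}

\begin{theo} \label{theo:hasse}
Let $X$ be a smooth prime Fano threefold of degree $18$ over a number field $k$.
Then $X(k)$ is dense in $\prod_w X(k_w)$, where $w$ runs over the places of $k$.
In particular, $X(k)\neq\emptyset$ if $X$ has points everywhere locally.
\end{theo}

Given Proposition~\ref{prop:integral}, this is an instance of the fibration
method of \cite{CTSSD} and \cite{Sko}. We spell out the argument.

\begin{proof}
Suppose that we are given points $x_w\in X(k_w)$ for all $w$, and a finite set
of places $T$ at which they are to be approximated. We are free to enlarge $T$,
and we include the archimedean places.

We may assume that \eqref{eqn:smooth} extends to a smooth morphism with
geometrically integral fibers over the projective line over the ring of
$T$-integers. The Lang--Weil estimate is uniform in this family. After enlarging
$T$ again, for $w\notin T$ each fiber over a point of $\bP^1(\mathbb F_w)$ has
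an $\mathbb F_w$-point. Hensel's lemma gives
\begin{equation} \label{eqn:local}
F_{\xi}(k_w)\neq\emptyset
\quad\text{for all } w\notin T \text{ and all } \xi\in\bP^1(k_w).
\end{equation}

For $w\in T$, lift $x_w$ to $z_w\in Z(k_w)$. As $Z$ is smooth, a small
perturbation puts $z_w$ in $f^{-1}(B)$, where $f$ is smooth. Choose
$\xi\in B(k)$ close to $f(z_w)$ for all $w\in T$. By the implicit function
theorem, $f^{-1}(\xi)=F_{\xi}\setminus R$ has $k_w$-points $z'_w$ close to $z_w$.
Together with \eqref{eqn:local}, this shows that the flag threefold $F_{\xi}$ has
points everywhere locally. Proposition~\ref{prop:flag}(3) gives a point of
$F_{\xi}(k)$ close to each $z'_w$, and so outside $R$. Its image in $X$
approximates the $x_w$ for $w\in T$.
\end{proof}

Kuznetsov and Prokhorov showed that $X$ is unirational over $k$ whenever
$X(k)\neq\emptyset$ \cite[Th.~1.1]{KP}. Hence:
\begin{coro}
Over a number field, $X$ is unirational if and only if it has points
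everywhere locally.
\end{coro}

\section{Conics and quadratic points}
\label{sect:conics}

We return to an arbitrary field $k$ of characteristic zero. To put points in
general position we use two standard facts. A proper variety with a
$k((s))$-point has a $k$-point. On a smooth geometrically irreducible variety
with a $k$-point, the $k((s))$-points are Zariski dense.

\begin{prop} \label{prop:quadratic}
Assume that $\bO$ is split and that $X$ has a point over a quadratic extension
$L/k$. Then $X(k)\neq\emptyset$.
\end{prop}
\begin{proof}
We claim that a general pair of geometric points $(x,x')\in X\times X$, regarded
as vectors in $\fg$, satisfies:
\begin{enumerate}
\item[(a)] $\kappa(x,x')\neq0$;
\item[(b)] the linear form $\xi\mapsto\kappa(\xi,[x,x'])$ on $\Lambda$ is nonzero,
and its kernel is a point of $B$.
\end{enumerate}
Since $X$ spans $\bP(\Lambda^{\perp})$, a bilinear form vanishing on $X\times X$
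vanishes on the codimension-two subspace $\Lambda^{\perp}\subset\fg$. It then has
rank at most four. This gives (a). For $\xi\neq0$, the rank of the form
$\kappa(\xi,[\cdot,\cdot])$ is the dimension of the adjoint orbit of $\xi$, which
is at least six. Applying this to the finitely many zeros of $\delta$ on $\bP^1$
gives (b).

The Weil restriction of $X_L$ to $k$ is a form of $X\times X$ with a $k$-point.
Replacing $k$ by $k((s))$, we may thus assume that there is a conjugate pair
$x,x'\in X(L)$ satisfying (a) and (b).

By the Bruhat decomposition, every pair of points of $\Sigma$ is geometrically
conjugate under $G$ to a pair of long root vectors. By (a), the two roots are
opposite. Hence $x$, $x'$, and $[x,x']$ span a copy of $\fsl_2$ attached to a
long root. Its nilpotent elements form a smooth conic $N\subset\Sigma$, which is
Galois invariant and so defined over $k$.

Let $\xi\in B$ be the point given by (b). It is also Galois invariant. It is
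orthogonal to $x$, $x'$, and $[x,x']$, so $N\subset Y_{\xi}$.
Corollary~\ref{coro:line} gives $F_{\xi}(k)\neq\emptyset$, and we conclude by
\eqref{eqn:meet}.
\end{proof}

\section{The Brauer class of the fibration}
\label{sect:brauer}

Let $\eta$ be the generic point of $\bP^1$. Write $E$, $A$, and $\beta$ for the
data attached in Section~\ref{subsect:flag} to the flag threefold $F_{\eta}$ over
$k(\bP^1)$.

\begin{prop} \label{prop:curve}
The algebra $E$ is the function field of a double cover $\pi:C\ra\bP^1$, where
$C$ is smooth, projective, and geometrically integral of genus $g\le2$. The
class $\beta$ lies in $\Br(C)[3]$.
\end{prop}
\begin{proof}
The generic fiber of $f$ is the complement in $F_{\eta}$ of a subset of
codimension at least two. So the Picard group of $F_{\eta}$ over
$\bar k(\bP^1)$ is a quotient of $\Pic(Z_{\bar k})/\bZ M$, and has rank one.
It follows that the Galois group of $\bar k(\bP^1)$ exchanges the two projections
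to $\bP^2$. Hence $E\otimes_k\bar k$ is a field.

The family $\cF\ra\bP^1$ is smooth and projective over $B$. Thus $\pi$ is
\'etale over $B$ and has at most six branch points, which gives $g\le2$.

The variety $F_{\eta}$ has a point over $k(Z)$. By
Proposition~\ref{prop:flag}(1), $\beta$ vanishes in the function field of
$$W=Z^{\mathrm{sm}}\times_{\bP^1}C.$$
Let $c\in C$ be a closed point. The fiber $W_c$ is a geometrically integral
divisor of multiplicity one. So the residue of $\beta$ at $c$ lies in the kernel
of
$$H^1(k(c),\bZ/3\bZ)\ra H^1(k(W_c),\bZ/3\bZ).$$
This map is injective because $k(c)$ is algebraically closed in $k(W_c)$. Hence
$\beta$ is unramified.
\end{proof}

\begin{rema}
A curve of genus two with a three-torsion Brauer class appears in Kuznetsov's
description of the derived category of $X$ \cite{Kuz}; see also \cite{KR}. We
will not need to compare it with $(C,\beta)$.
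\end{rema}

Call a closed point $t\in\bP^1$ \emph{neutral} if $\beta(c)=0$ in $\Br(k(c))$ for
some point $c\in C$ over $t$. By \eqref{eqn:iota}, this then holds for all $c$
over $t$.

\begin{prop} \label{prop:neutral} \
\begin{enumerate}
\item If $\bO$ is split and $t$ is neutral, with residue field $L$, then
$X(L)\neq\emptyset$.
\item If $X(L)\neq\emptyset$ for an extension $L/k$ of degree prime to three then
there is a neutral point of degree dividing $[L:k]$.
\end{enumerate}
\end{prop}
\begin{proof}
(1) The completion of $k(\bP^1)$ at $t$ is isomorphic to $L((s))$. The Brauer
group of a complete local ring equals that of its residue field, so $\beta$
vanishes over $E\otimes_{k(\bP^1)}L((s))$. By Proposition~\ref{prop:cycles}(1),
applied over $k(\bP^1)$, the variety $F_{\eta}$ has a zero-cycle of degree three.
Proposition~\ref{prop:flag}(2) gives it a point over $L((s))$. By
\eqref{eqn:meet}, $X$ has a point over $L((s))$, and so over $L$.

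(2) The variety $f^{-1}(B)$ has points over $L((s))$, and $f$ is open on these
for the $s$-adic topology. Choose one whose image is not in $\bP^1(L)$. It gives
an embedding $k(\bP^1)\subset L((s))$ over which $F_{\eta}$ has a point. Hence
$\beta$ vanishes over any field factor $E'$ of $E\otimes_{k(\bP^1)}L((s))$.

Let $\cO'$ be the valuation ring of $E'$ and $L'$ its residue field, so that
$[L':L]\le2$. Let $c$ be the image of the closed point under $\Spec(\cO')\ra C$.
As $\Br(\cO')$ injects into $\Br(E')$, the class $\beta(c)$ vanishes over $L'$.
The degree $[L':k]$ is prime to three, so $\beta(c)=0$. The residue field of
$\pi(c)$ embeds in $L$.
\end{proof}

\begin{coro} \label{coro:criterion}
The threefold $X$ has a rational point if and only if $\bO$ is split and $\bP^1$
has a neutral rational point.
\end{coro}

\section{Zero-cycles via Riemann--Roch}
\label{sect:index}

\subsection{Lowering the degree}
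Riemann--Roch for orders in division algebras goes back to Witt \cite{Witt}, and
Salberger applied such orders to zero-cycles on Severi--Brauer fibrations
\cite{Sal}. Here we also use that bicanonical divisors in genus two come from
$\bP^1$.

\begin{prop} \label{prop:RR}
If $\bP^1$ has a neutral point of degree prime to three then it has a neutral
point of degree at most two.
\end{prop}
\begin{proof}
If $\beta=0$ then every point is neutral. So we assume that $A$ is a division
algebra. Let $\cA$ be a maximal order in $A$ over $C$. It is an Azumaya algebra
by Proposition~\ref{prop:curve}. As a vector bundle it is self-dual, of rank
nine and degree zero.

Let $t$ be a neutral point of degree $d$ prime to three. Set
$$m=\begin{cases} 2 & \text{if } g=2,\\ 1 & \text{if } g\le1,\end{cases}$$
and choose positive integers $a$ and $b$ with $3b-ad=m$. Write
$$a\,\pi^*t=\sum_c n_c\,c.$$
At each $c$ over $t$, the completion of $\cA$ is isomorphic to
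$\mathrm M_3(\widehat{\cO}_c)$. Let $\varpi_c$ be a uniformizer. Define
$\cI\subset\cA$ as the right ideal that agrees with $\cA$ away from
$\pi^{-1}(t)$ and has completions
$$\operatorname{diag}(\varpi_c^{n_c},1,1)\cdot\mathrm M_3(\widehat{\cO}_c).$$
The quotient $\cA/\cI$ has length $3n_c$ at $c$, so $\deg\cI=-6ad$. Therefore
$$\chi(\cI\otimes\pi^*\cO(b))=-6ad+18b+9(1-g)=6m+9(1-g)>0.$$

Take a nonzero section $u$ of this bundle. Its reduced norm is a section of
$\pi^*\cO(3b)$, which is nonzero because $A$ is a division algebra. It vanishes
along $a\,\pi^*t$. The residual divisor is an effective divisor
$$\Delta\in|\pi^*\cO(m)|.$$

Suppose that $\beta(c)\neq0$ at a closed point $c$. Then $c$ does not lie over
$t$, and $\cA\otimes k(c)$ is a division algebra. Locally at $c$, the section $u$
is thus a power of a uniformizer times a unit of $\cA$. So the multiplicity of
$\Delta$ at $c$ is divisible by three.

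If $g\le1$ then $\deg\Delta=2$. If $g=2$ then
$\pi_*\cO_C=\cO\oplus\cO(-3)$, so $\Delta$ is the pullback of an effective divisor
of degree two on $\bP^1$. In either case, each point $c$ in the support of
$\Delta$ has multiplicity $1$, $2$, or $4$, and $\pi(c)$ has degree at most two.
By the previous paragraph, $\pi(c)$ is neutral.
\end{proof}

\subsection{Application to closed points}

\begin{theo} \label{theo:index}
Let $X$ be a smooth prime Fano threefold of degree $18$ over a field $k$ of
characteristic zero. The index of $X$ divides six, and $X$ has a closed point of
degree equal to its index. In particular, if $X$ has a zero-cycle of degree one
then $X(k)\neq\emptyset$.
\end{theo}
\begin{proof}
Assume first that the index is one. Then $X$ has a closed point of odd degree, so
$\bO$ is split. It also has a closed point of degree prime to three. By
Propositions~\ref{prop:neutral}(2) and \ref{prop:RR}, there is a neutral point of
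degree at most two. By Proposition~\ref{prop:neutral}(1), $X$ has a point over
an extension of degree at most two. Proposition~\ref{prop:quadratic} gives
$X(k)\neq\emptyset$.

Assume next only that $\bO$ is split. Proposition~\ref{prop:cycles}(1) for any
$\xi\in B(k)$, together with \eqref{eqn:meet}, gives an effective zero-cycle of
degree three on $X$. So the index is one or three. In the second case this cycle
is a closed point.

Finally, assume that $\bO$ is not split. Then the index is even. Let $L$ be a
quadratic splitting field of $\bO$. An effective zero-cycle of degree three on
$X_L$ pushes forward to one of degree six on $X$. If the index is six, this cycle
is a closed point. Otherwise the index is two. The index of $X_L$ then divides
both two and three, so $X(L)\neq\emptyset$ by the first case.
\end{proof}

\section{Examples via specialization}
\label{sect:examples}

\subsection{Twisting linear sections}
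We use the standard specialization of equivariant maps to fixed points, as in the
appendix by Koll\'ar and Szab\'o to \cite{RY}.

Let $\mu=(\mu_n)^r$ act linearly on a smooth projective variety $\Omega$ over a
field $k_0$. Let $Y\subset\Omega$ be cut out by a $\mu$-stable space of linear
forms. Put $k=k_0((s_1))\cdots((s_r))$, and let $Y'\subset\Omega'$ be the twists
over $k$ by the $\mu$-torsor $\{u_i^n=s_i\}$.

\begin{lemm} \label{lemm:twist}
Suppose that $Y$ has no $\mu$-fixed $k_0$-point. Then any sufficiently small
$s_r$-adic perturbation of the linear equations of $Y'$ defines a subvariety of
$\Omega'$ without $k$-points.
\end{lemm}
\begin{proof}
A $k$-point of $Y'$ is an equivariant morphism
$$\Spec k_0((u_1))\cdots((u_r))\ra Y.$$
Specializing $u_r,\ldots,u_1$ successively to zero gives a fixed $k_0$-point.
Hence $Y'(k)=\emptyset$. By Greenberg's theorem \cite{Greenberg}, integral
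equations for $Y'$ have no primitive solution modulo some power of $s_r$. This
property is preserved by small perturbations.
\end{proof}

By Bertini's theorem, there are arbitrarily small perturbations that are smooth of
the expected dimension.

\subsection{Degree 18}
The condition on neutral points in Corollary~\ref{coro:criterion} cannot be
dropped.

\begin{exam}
Take $\bO$ split over $\bQ$, and let $\mu_3$ be the center of
$\mathrm{SL}_3\subset G$. Its eigenspaces give
$$\fg=\fsl(W)\oplus W\oplus W^{\vee}, \qquad \dim W=3.$$
Nonzero elements of $W$ and $W^{\vee}$ are conjugate to short root vectors, and
points of $\Sigma$ act on $V=\bQ\oplus W\oplus W^{\vee}$ with square zero. So
each fixed point of $\Sigma$ has the form $w\otimes y\in\fsl(W)$ with $y(w)=0$.

Identify $W=\bQ(\theta)$, where $\theta^3=2$. Let $\Lambda\subset\fsl(W)$ be
spanned by multiplication by $\theta$ and by $\theta^2$. A rational fixed point
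orthogonal to $\Lambda$ would satisfy
$$y(w)=y(\theta w)=y(\theta^2w)=0,$$
which is impossible. Lemma~\ref{lemm:twist} gives a smooth $X$ of degree $18$ over
$\bQ((s))$ without rational points. Its octonion algebra splits over a cubic
extension, so it is split. By the proof of Theorem~\ref{theo:index}, $X$ has
index three.
\end{exam}

\subsection{Degree 16}
Theorem~\ref{theo:index} does not extend to all geometrically rational prime Fano
threefolds. As for the conic bundles of \cite{CTC}, the failure comes from a
scheme of length six that splits into two cubic points.

\begin{prop} \label{prop:sixteen}
There exists a smooth prime Fano threefold of degree $16$, over a field of
characteristic zero, with a zero-cycle of degree one and no rational point.
\end{prop}
\begin{proof}
Let $\Omega$ be the Lagrangian Grassmannian of an orthogonal sum
$V_1\oplus V_2\oplus V_3$ of symplectic planes. Its smooth linear sections of
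codimension three are prime Fano threefolds of degree $16$. Let $(\mu_2)^2$ act
by signs on $V_1$ and $V_2$. A fixed Lagrangian is a sum of three lines, one in
each $V_i$. So the fixed locus is the Segre variety
$$\bP(V_1)\times\bP(V_2)\times\bP(V_3)\subset\bP(V_1\otimes V_2\otimes V_3),$$
and $V_1\otimes V_2\otimes V_3$ is an eigenspace of the Pl\"ucker space.

Three generic trilinear forms cut the Segre variety transversally in six points,
with Galois group $\mathfrak S_6$ by the uniform position theorem. Let $k_0$ be
the fixed field of $\mathfrak S_3\times\mathfrak S_3$. Over $k_0$, the
intersection consists of two closed points of degree three. Extend the three
forms by zero on the other eigenspaces, and let $Y\subset\Omega$ be their zero
locus.

Then $Y$ has no fixed $k_0$-point, so Lemma~\ref{lemm:twist} gives smooth
perturbations of $Y'$ without rational points. Each fixed point of degree three
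gives a point of $Y'$ over a cubic extension of $k$, at which the three equations
have independent differentials. By Hensel's lemma, this point persists under small
perturbations. The resulting threefold has zero-cycles of degrees $3$ and $16$.
\end{proof}

\begin{ques}
Do smooth prime Fano threefolds of degrees $12$ and $16$ over number fields
satisfy the Hasse principle? In degree $12$, does a zero-cycle of degree one force
a rational point?
\end{ques}

\end{document}
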